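\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{dfnz}[teo]{Definition}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\ep{\varepsilon}
\def\tr{\operatorname{tr}}
\def\Id{\mathrm{Id}}
\def\cK{\mathcal K}
\def\cR{\mathcal R}
\def\cV{\mathcal V}
\def\sk{\mathsf k}

\title{Nonrigid gradient Ricci solitons with constant scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every sufficiently large dimension we construct a complete Riemannian manifold with constant scalar curvature which satisfies
$$Ric+\nabla^2f=-g$$
and is not locally the product of an Einstein manifold and a Euclidean space. Thus the expanding counterpart of Cao's rigidity conjecture is false. The same metric and potential form a gradient $\rho$--Einstein soliton for every value of $\rho$. The proof reduces the equations to finitely many identities between rational functions, by means of equivariant harmonic maps into complex hyperbolic spaces.
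\end{abstract}

\maketitle

\section{Introduction and statement of the results}

The most studied generalization of the Einstein condition is the gradient Ricci soliton equation
$$Ric+\nabla^2f=\lambda g ,$$
whose solutions are called shrinking, steady or expanding when $\lambda$ is positive, zero or negative. Catino and Mazzieri \cite{CM} placed it in the family of gradient $\rho$--Einstein solitons
\begin{equation}\label{rho}
Ric+\nabla^2f=\rho R\,g+\lambda g .
\end{equation}
They showed that for $\rho\neq0$ the potential is rectifiable, that is, $|\nabla f|$ is locally constant on regular level sets. They also asked how much rigidity can be drawn from this.

The most constrained members of the family are the pairs $(g,f)$ which solve \eqref{rho} for two different values of $\rho$. They then solve it for all values, and they are precisely the gradient Ricci solitons with constant scalar curvature. The standard examples were singled out by Petersen and Wylie \cite{PW1}.

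\begin{dfnz}
A complete gradient Ricci soliton is {\em rigid} if it is covered by the product of an Einstein manifold and a Euclidean space, with $f=\lambda|x|^2/2$ on the Euclidean factor.
\end{dfnz}

Does constant scalar curvature imply rigidity? A steady soliton with constant scalar curvature is Ricci flat \cite{PW1}. For shrinking solitons, a positive answer is known as Cao's conjecture. It was proved in dimension four by Cheng and Zhou \cite{CZ}, in dimension five by Hor\'acio \cite{H}, and in \cite{LLOQWZ} when the critical set of $f$ is totally geodesic. For both shrinking and expanding solitons, the answer is positive in dimension three \cite{PW2}, under radial flatness \cite{PW1}, when the Ricci tensor has constant rank \cite{FG}, and for K\"ahler metrics in every dimension \cite{HLOWZ}. To our knowledge, no complete nonrigid Riemannian example of either sign was known. We show that the answer is negative in general.

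\begin{teo}\label{main}
There is $n_0$ such that, for every $n\geq n_0$, the space $\RR^n$ carries a complete gradient expanding Ricci soliton which has constant scalar curvature and is not rigid. With the normalization $\lambda=-1$, one of its Ricci eigenvalues takes every value in $[-1,-1/2)$.
\end{teo}

\begin{cor}\label{cor}
For every $n\geq n_0$ and every $\rho\in\RR$, there is a complete $n$--dimensional solution of \eqref{rho} with constant scalar curvature and nonparallel Ricci tensor.
\end{cor}

Theorem~\ref{main} does not settle Cao's conjecture, which concerns shrinking solitons. It does show that a proof in all dimensions must use the sign of $\lambda$, in contrast with the K\"ahler case. We make no attempt to estimate $n_0$.

Constant scalar curvature overdetermines the soliton equation, even in cohomogeneity one, so we have to solve the equations exactly. We prescribe a base metric, rational in a suitable radial coordinate, on which $f=-r^2/2$ has constant Laplacian. We then realize the tensor $Ric+\nabla^2f+g$ as the pull--back metric of an $f$--harmonic map into a symmetric space. When the critical set of $f$ has infinite codimension, this problem has an explicit formal solution (Lemma~\ref{limit}). The main work is to correct it to an exact solution in large finite codimension, keeping all the coefficients positive.

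Several ingredients come from earlier work. The passage from harmonic maps to solitons follows Lott \cite{Lo}; see also \cite{Mu}, and \cite{LT} for one--dimensional extensions. Equivariant harmonic maps built from spherical harmonics go back to Smith \cite{Sm}. The use of a sphere of large dimension to obtain a first order limit is due to Perelman \cite{Pe}. Our positivity argument is in the spirit of Handelman \cite{Ha}, and the idea of fitting a high--dimensional system to a prescribed solution is close to Tao's \cite{Ta}.

In Section~\ref{s2} we derive the equations. In Section~\ref{s3} we develop the algebra needed to solve them. The base metric is defined in Section~\ref{s4}, and Theorem~\ref{main} is proved in Section~\ref{s5}. Section~\ref{s6} lists some open questions.

\section{Solitons from equivariant harmonic maps}\label{s2}

Given a Riemannian manifold $(B,g_B)$ and a function $f$ on it, we set
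$$S=Ric_B+\nabla^2f+g_B,\qquad \Delta_f=\Delta-\langle\nabla f,\nabla\,\cdot\,\rangle .$$

\begin{prop}\label{lott}
Let $B$ be complete. Let $h$ be a smooth map from $B$ to the positive symmetric $\ell\times\ell$ matrices of determinant one, such that
$$\operatorname{div}(e^{-f}h^{-1}dh)=0,\qquad S=\tfrac14\tr(h^{-1}dh\otimes h^{-1}dh).$$
Then $g=g_B+dx_0^2+e^{2x_0/\sqrt\ell}\,h_{ij}\,dx^idx^j$ is a complete metric on $M=B\times\RR\times\RR^\ell$. It satisfies $Ric+\nabla^2f=-g$ and $R=-\dim M-\Delta_Bf$.
\end{prop}

\begin{proof}
Put $k=e^{2x_0/\sqrt\ell}h$. The function $\log\sqrt{\det k}=\sqrt\ell\,x_0$ has vanishing Hessian on $B\times\RR$. Hence the horizontal part of $Ric+\nabla^2f$ is
$$Ric_B+\nabla^2f-\tfrac14\tr(k^{-1}dk\otimes k^{-1}dk)=-g_B-dx_0^2 .$$
The mixed part vanishes. With $\tilde f=f-\sqrt\ell\,x_0$, the vertical part is $-\frac12k\,e^{\tilde f}\operatorname{div}(e^{-\tilde f}k^{-1}dk)=-k$. Taking the trace gives $R$. Finally, a Cauchy sequence projects into a compact subset of $B\times\RR$, over which $g$ is uniformly equivalent to a product metric.
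\end{proof}

Let $m\geq4$ be even and let $N=m-1$. On the unit sphere $\mathbb S^N\subset\mathbb C^{m/2}$, let $V$ be the Hopf field, $\theta$ its dual form, and $g_{\mathbb S}=\theta^2+g_H$ the round metric. We take $B=\RR^m\times\RR^d$, with coordinates $\tau$ on $\RR^d$, and
\begin{equation}\label{base}
g_B=dr^2+w^2g_{\mathbb S}+X(d\tau+\psi\theta e_*,\,d\tau+\psi\theta e_*),\qquad f=-r^2/2 .
\end{equation}
Here $X$ is a positive symmetric matrix and $e_*$ is a fixed unit vector with $Xe_*=ye_*$. The functions $w/r$, $X$ and $\psi/r^2$ are smooth in $r^2$, and $w'(0)=1$. We also assume that $w^{2N}\det X$ is a constant multiple of $r^{2N}$. Then $B$ is complete,
$$\Delta f=-m,\qquad|\nabla f|^2=-2f ,$$
and $\Delta_f\phi=W^{-1}(W\phi')'$ for radial functions, where $W=r^Ne^{r^2/2}$.

The formulas for a Riemannian submersion with flat fibers (see \cite[Chapter 9]{Be}) give $S=S_{rr}dr^2+S_\Sigma$, where
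$$S_\Sigma=S_X(d\tau,d\tau)+2S_*\,\theta\,d\tau_*+S_V\theta^2+S_Hg_H .$$
Setting
$$\mathcal F=\frac{\psi'^2}{2w^2}+\frac{(m-2)\psi^2}{w^4},\qquad \mathcal J=-\frac{w^2}{2W}\Big(\frac{Wy\psi'}{w^2}\Big)'+\frac{(m-2)y\psi}{w^2}$$
and $\varphi=m-2+w^2(1-\Delta_f\log w)$, one has
\begin{equation}\label{S}
\begin{aligned}
S_X&=X-\tfrac12(\Delta_fX-X'X^{-1}X')+y^2\mathcal F\,e_*e_*^T,\\
S_*&=\mathcal J+\psi S_X(e_*,e_*),\qquad S_H=\varphi-2y\psi^2/w^2,\\
S_V&=\varphi-\tfrac12y\psi'^2+2\psi\mathcal J+\psi^2S_X(e_*,e_*),\\
\tr S&=d+N(N-1)\Big(\frac1{w^2}-\frac1{r^2}\Big)+N\Big(\frac1{r^2}-\frac{w'^2}{w^2}\Big)-\tfrac14\tr(X^{-1}X')^2-y\mathcal F .
\end{aligned}
\end{equation}
The inner products of the forms $d\tau^i$ are the entries of $\Gamma=X^{-1}+(\psi^2/w^2)e_*e_*^T$.

\begin{dfnz}
A {\em block} consists of a positive function $u$, a constant $c>0$, and a finite list of {\em terms} $c_\mu\mu$ such that $\sum c_\mu\mu=c-u$. The $c_\mu$ are positive constants. The function $u$ is smooth in $r^2$, and $\mu$ is $r^{2l_\mu}$ times a positive smooth function of $r^2$, for an integer $l_\mu\geq0$. The same $\mu$ may be listed more than once. Each term carries a finitely supported probability distribution of {\em frequencies}
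$$(q,v)\in\{-l_\mu,-l_\mu+2,\dots,l_\mu\}\times\RR^d,$$
whose expectation is denoted by $\EE_\mu$.
\end{dfnz}

For each block and each term we put
$$U=\frac{\Delta_fu^{-1/2}}{u^{-1/2}},\qquad Q_\mu=\frac{\Delta_f\sqrt{\mu/u}}{\sqrt{\mu/u}}-U,\qquad \zeta_\mu=l_\mu(l_\mu+m-2),\qquad K_\mu=Q_\mu-\frac{\zeta_\mu}{w^2}.$$
Given finitely many blocks, and quantities $\phi_\mu$ attached to their terms, we write
$$\langle\phi_\mu\rangle=\frac4N\sum_{\rm blocks}\sum_\mu\frac{c_\mu\mu}{u}\,\phi_\mu,\qquad \bar U=\frac4N\sum_{\rm blocks}U .$$

\begin{prop}\label{system}
Let $G_0$ be a constant positive symmetric $d\times d$ matrix. Suppose that each block is given a vector $A(r)\perp e_*$, smooth in $r^2$, with $\Gamma A=A/y$. Assume the following.
\begin{itemize}
\item[(a)] In each block, $\EE_\mu q=0$ and $\sum_\mu c_\mu\mu\,\EE_\mu v=-uA$.
\item[(b)] Every frequency of the term $\mu$ satisfies $K_\mu=\Gamma(v,v)-2\,v\cdot A/y-2qv_*\psi/w^2$.
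\item[(c)] $S_X=G_0+4\sum_{\rm blocks}AA^T+N\langle\EE_\mu vv^T\rangle$, \ $S_*e_*=N\langle\EE_\mu qv\rangle$, \ $S_V=N\langle\EE_\mu q^2\rangle$.
\item[(d)] $S_V+(m-2)S_H=N\langle\zeta_\mu\rangle$.
\item[(e)] $\tr S=\tr(G_0\Gamma)+4\sum_{\rm blocks}(U-|A|^2/y)$.
\end{itemize}
Then there is a map $h$ as in Proposition~\ref{lott}.
\end{prop}

\begin{proof}
Let $Y_{l,q}$ be the vector formed by an orthonormal basis of the spherical harmonics of bidegree $(\frac{l+q}2,\frac{l-q}2)$, scaled so that $|Y_{l,q}|=1$. By unitary invariance,
$$\langle dY_{l,q},Y_{l,q}\rangle=iq\theta,\qquad |dY_{l,q}|^2=q^2\theta^2+\frac{l(l+m-2)-q^2}{m-2}\,g_H .$$
To a block we associate the vector $Z$ with one timelike component $\sqrt{c/u}$ and with spacelike components
$$\sqrt{c_\mu\mu\,\mathrm{Prob}_\mu(q,v)/u}\;\,Y_{l_\mu,q}\;e^{iv\cdot\tau}.$$
It is smooth and its Hermitian square is $-1$. So it defines a map into a complex hyperbolic space.

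By (a), the horizontal differential of $Z$ is $(d-iA\cdot d\tau)Z$. The form $e^{-f}A\cdot d\tau$ is coclosed. Hence the covariant $f$--Laplacian multiplies the timelike component by $U-|A|^2/y$, and a spacelike component by
$$U+K_\mu-\Gamma(v-A,v-A)+2qv_*\psi/w^2 .$$
These factors agree by (b). Thus the map is $f$--harmonic, and the trace of its pull--back metric is $U-|A|^2/y$. The pull--back metric has no mixed radial components. By (a), its restriction to the level sets of $r$ is
$$(A\cdot d\tau)^2+\sum_\mu\frac{c_\mu\mu}u\,\EE_\mu\Big[(q\theta+v\cdot d\tau)^2+\frac{\zeta_\mu-q^2}{m-2}\,g_H\Big].$$

The standard representation embeds complex hyperbolic space totally geodesically in the real positive matrices of determinant one. At distance $s$ from the base point the eigenvalues other than $1$ are $e^{\pm2s}$, each twice. So $\frac14\tr(h^{-1}dh)^2$ is four times the hyperbolic metric. Let $h$ be the direct sum of these matrices over all blocks and of $\operatorname{diag}(e^{2\alpha_i(\tau)})$, where the linear forms $\alpha_i$ satisfy $\sum\alpha_i=0$ and $\sum\alpha_i^2=G_0$. Then $h$ is $f$--harmonic. Its pull--back metric agrees with $S$ on the level sets by (c) and (d), and it has the same trace by (e).
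\end{proof}

We shall find the terms first and the frequencies afterwards. The link is given by the following two functions of two radii:
\begin{align}
H(r,r')&=\frac4N\sum_{\rm blocks}\sum_\mu\frac{c_\mu\mu(r')}{u(r')}\,Q_\mu(r),\label{H}\\
H^*(r,r')&=\frac1N\tr_{g_B(r)}\big(S_\Sigma(r')-G_0\big)+\frac4N\sum_{\rm blocks}\frac{2A(r)\cdot A(r')-|A(r')|^2}{y(r)} .\label{Hstar}
\end{align}

\begin{lemma}\label{energy}
The function $H$ satisfies
\begin{equation}\label{en}
\big(W^2(\bar U-H(r,r))\big)'=W^2\,\partial_2H(r,r),
\end{equation}
even if the $c_\mu$ have arbitrary signs. If {\rm(e)} holds, then $H^*$ satisfies the same identity.
\end{lemma}

\begin{proof}
In one block, put $\xi_0=u^{-1/2}$, $\xi_\mu=\sqrt{\mu/u}$ and $\mathcal E=\sum c_\mu\xi_\mu'^2-c\,\xi_0'^2$. From $\sum c_\mu\xi_\mu^2-c\,\xi_0^2=-1$ we get
$$\mathcal E=U-\sum c_\mu\xi_\mu^2Q_\mu,\qquad (W^2\mathcal E)'=W^2\sum c_\mu(\xi_\mu^2)'Q_\mu .$$
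Summing over the blocks gives \eqref{en}.

Since $\Delta f$ and $|\nabla f|^2+2f$ are constant, the contracted Bianchi identity reads $\operatorname{div}S-S(\nabla f,\cdot)=\frac12d\tr S$. Its radial component is $(W^2S_{rr})'=W^2\tr S_\Sigma'$. By (e) we have $\bar U-H^*(r,r)=S_{rr}/N$, while $\partial_2H^*(r,r)=\tr S_\Sigma'/N$.
\end{proof}

\section{A moment problem for rational functions}\label{s3}

Put $\ep=N^{-1/6}$ and $s=r^2/N$. We use the radial coordinate $z\in[0,1/3)$ and the functions defined by
\begin{equation}\label{coord}
T=1+z,\quad D=3-z,\quad E=1-3z,\quad y=\frac DE,\quad s=zy^2,\quad w^2=3Nzy .
\end{equation}
Then $1+s=T^3/E^2$ and $ds/dz=3T^2D/E^3$. Consequently
$$\partial:=(1+s)\frac d{ds}=\frac{TE}{3D}\frac d{dz},\qquad \Delta_f=2\partial+\frac1N\Big(4s\frac{d^2}{ds^2}+2\frac d{ds}\Big),\qquad\Theta:=|\nabla z|^2=\frac{4zE^4}{9NT^4}.$$
All our functions will be rational in $z$. The second order part of $\Delta_f$ is singular at $z=-1$. This point lies outside the geometric range, but its poles have to be matched. Near it we use
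$$t=\frac T{\ep E},\qquad L_j=z+\frac{1-\ep j}{1+3\ep j}\quad(0\leq j\leq13),\qquad\Pi(t)=\prod_{j=0}^{13}(t-j).$$
Thus $L_0=T$, the zero of $L_j$ is $t=j$, and $z=1/3$ corresponds to $t=\infty$.

A {\em monomial} is an expression $\mu=z^{l_\mu}D^{n_\mu}\prod L_j^{p_j}$ with integer exponents and $l_\mu,n_\mu\geq0$. Its {\em weight} is
$$a_\mu=l_\mu+\textstyle\sum_jp_j-n_\mu/2 .$$
A {\em polynomial} $F$ is a formal linear combination of monomials, in which $z,D,L_0,\dots,L_{13}$ are independent variables. Its value $\bar F$ lies in the ring of functions $\cR=\RR[z,L_0^{-1},\dots,L_{13}^{-1}]$. We denote by $I$ the ideal of polynomials with value zero. A polynomial is {\em outer} if it involves only $z,D,T$.

We let $N\to\infty$. A polynomial is $O(\ep^c)$ if its monomials lie in a fixed finite set and its coefficients are $O(\ep^c)$. An element of $\cR$ is $O(\ep^c)$ if it is the value of such a polynomial. {\em Bounded} means $O(1)$. Since $L_j-T=O(\ep)$ in $\cR$,
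\begin{equation}\label{outer}
\text{every bounded element of $\cR$ is a bounded outer element plus $O(\ep)$.}
\end{equation}

There will be five types of blocks, with the following functions $u$.
$$\begin{array}{c|ccccc}
k&1&2&3&4&5\\\hline
u_k&E/T&D/T&E&D&ED\\
\bar N_k&31/32&33/32&9/32&39/32&1/2
\end{array}$$
We use $m_k$ blocks of type $k$, where $N_k:=4m_k/N=\bar N_k+O(1/N)$. Note that $\sum\bar N_k=4$. The terms of a block of type $k$ are those of a polynomial $F_k$. For any $F=(F_1,\dots,F_5)$, formula \eqref{H} defines a function
$$H_F(z,z')=K_F(z,z')+\frac{g_F(z')}{3z\,y(z)},$$
where $K_F$ is obtained by replacing $Q_\mu$ with $K_\mu$, and $g_F=\langle\zeta_\mu\rangle/N$. Since $Q_\mu$ is a quadratic polynomial in the exponents of $\mu$, {\em adding elements of $I^3$ to the $F_k$ changes neither $\bar F_k$ nor $H_F$.}

Let $\cV$ be the space of rational functions $\kappa(t)$ which vanish at infinity and for which $t^4\Pi^2\kappa$ is a polynomial. Let $\cV_i$ consist of those which are $O(t^{-i})$ at infinity. We set
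$$\cK=\Big\{\frac{\alpha+\kappa(t)}y+\frac\beta{y^2}\ :\ \alpha,\beta\in\RR,\ \kappa\in\cV\Big\}.$$
This is the space of rational functions of $z$ which vanish at $1/3$ and whose only poles on the Riemann sphere are at $t=0$, of order at most $6$, and at $t=1,\dots,13$ and $z=3$, of order at most $2$. Estimates in $\cK$ refer to the coordinates $(\alpha,\beta,\kappa)$. We write $O_*$ for estimates in the stronger norm
$$|\alpha|+|\beta|+\|\kappa\|+\sum_{i=1}^3\frac{|\kappa^{(i)}|}{\omega_i},\qquad\omega_i=\ep^{(4-i)/4},$$
where $\kappa^{(i)}$ is the coefficient of $t^{-i}$ in the expansion at infinity.

\begin{lemma}\label{labels}
For a fixed monomial $\mu$ in a block of type $k$, the function $K_\mu$ belongs to $\cK$. Its coordinates are $(a_\mu/3,\,n_\mu/6,\,\kappa_\mu)+O(\ep)$, and its coordinate $\beta_\mu$ vanishes if $n_\mu=0$. Here
$$\kappa_\mu=\Theta_0\Big(\dot\eta+\eta^2+\frac{\delta_k\eta}t\Big)+\Big(\frac{2t}3+\frac1{18t^5}\Big)\eta-\frac13\sum p_j,\qquad\eta=\frac12\sum\frac{p_j}{t-j},\qquad\Theta_0=-\frac1{36t^4},$$
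the dot denotes $d/dt$, $\delta_1=\delta_2=1$ and $\delta_3=\delta_4=\delta_5=0$.
\end{lemma}

\begin{proof}
The operator $\Delta_f$ equals $\Theta\,(\partial_z^2+(\log W\sqrt\Theta)_z\,\partial_z)$. This gives the orders of the poles, the vanishing at $1/3$, and the assertion on $\beta_\mu$. There is no pole at $z=0$, because $\sqrt\mu$ is $r^{l_\mu}$ times a positive smooth function.

Cauchy's formula recovers $\kappa$ from the values of $yK_\mu$ on the circle $|t|=14$. There $z=-1+O(\ep)$, $y=1+O(\ep)$ and
$$\Delta_f=\Theta_0\partial_t^2+\big(\tfrac{2t}3+\tfrac1{18t^5}\big)\partial_t+O(\ep).$$
This yields $\kappa_\mu$. The numbers $\alpha$ and $\beta$ are then recovered on $|z-3|=1$. There $\kappa(t)=O(\ep)$, $L_j=T+O(\ep)$ and $\Delta_f=2\partial+O(\ep^6)$. It remains to note that
$$\partial\log z-\frac1{3zy}=\partial\log T=\frac1{3y},\qquad\partial\log D=-\frac1{6y}+\frac1{6y^2}.\qedhere$$
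\end{proof}

In the same way, the principal part of $yU$ at $t=0$ in a block of type $k$ is $\upsilon_k+O(\ep)$, where $\upsilon_k=\frac5{144}\delta_kt^{-6}$. We put $\upsilon=\sum\bar N_k\upsilon_k$.

To adjust $\kappa$ we use the monomials
$$Y_i=\prod_{j=0}^4L_{i-1+j}^{(-1)^j\binom4j}\quad(1\leq i\leq10),\qquad Z_i=\prod_{j=0}^iL_j^{(-1)^j\binom ij}\quad(1\leq i\leq3).$$
They have weight zero and value $1+O(\ep)$. The functions $\eta_i$ attached to the $Y_i$ by Lemma~\ref{labels} form a basis of $\{\pi(t)/\Pi:\deg\pi\leq9\}$. For an outer $\mu$ and $p\in\mathbb Z^{10}$, with $Y^p=\prod Y_i^{p_i}$, we have
\begin{equation}\label{quad}
\kappa_{\mu Y^p}=\kappa_\mu+\mathcal L_\mu(p)+\Theta_0\Big(\sum p_i\eta_i\Big)^2\in\cV_4 .
\end{equation}
Here $\mathcal L_\mu$ is linear, and its leading term at infinity is that of $\frac23t\sum p_i\eta_i$. We record three consequences.
\begin{itemize}
\item[(Y1)] $\mathcal L_\mu$ maps $\RR^{10}$ onto $\cV_4/\cV_{14}$, and the products $\Theta_0\eta_i\eta_j$ span $\cV_{14}$.
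\item[(Y2)] Hence the differences $\kappa_{\mu Y^p}-\kappa_\mu$, with $p\in\mathcal C:=\{-1,0,1\}^{10}$, span $\cV_4$.
\item[(Z)] By the same computation, $\kappa_{\mu Z_i}-\kappa_{\mu/Z_i}\in\cV_i\setminus\cV_{i+1}$ and $\kappa_{\mu Z_i}+\kappa_{\mu/Z_i}\in\cV_4$.
\end{itemize}

We turn to the positivity of the coefficients. Write $L_j=z+\epsilon_j$, and define
$$\Psi_j=\frac{z+L_j+2D+\epsilon_j/L_j+z/L_j}{7+\epsilon_j},\qquad\Psi=\frac1{14}\sum_j\Psi_j .$$
These polynomials have value $1$ and positive coefficients, and their monomials have weight at least $-1$. Put
$$\mathcal B_0=T^4(1+\Psi_0+\Psi_0^2),\qquad\mathcal B=T^4(1+\Psi+\Psi^2).$$

\begin{lemma}\label{pos}
Fix a finite set of monomials of weight at least $4$. Then $\mathcal B$ is congruent modulo $I^3$ to a bounded polynomial in which all of them occur. Its coefficients have a positive lower bound independent of $\ep$, and its monomials have weight at least $1$. The same holds for $\mathcal B_0$ among outer polynomials. Moreover, a bounded polynomial can be multiplied by a fixed outer element of $1+I^3$ so that all its monomials have weight at least $4$.
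\end{lemma}

\begin{proof}
Call $\mu$ supported if all the monomials of $\mu(1+\Psi+\Psi^2)$ occur. If $\mu$ is supported, adding a small positive multiple of $\mu(\Psi-1)^3$ keeps the coefficients positive and makes each monomial of $\mu\Psi$ supported. Any monomial of weight at least $4$ can be reached from $T^4$ through monomials of weight at least $4$: multiply first by the factors $z$ and $L_j$, and then by the factors $D$ and $1/L_j$. This proves the first assertion, and the outer case is identical. For the last one, multiply by $\phi(T-z)$, where $\phi(x)\equiv1$ modulo $(x-1)^3$ and $\phi$ is divisible by a high power of $x$.
\end{proof}

The next lemma solves the problem at $N=\infty$. For $P=\sum c_\mu\mu$, let $P^a$ and $P^n$ be the values of $\sum c_\mu a_\mu\mu$ and $\sum c_\mu n_\mu\mu$. We set
$$G_1=y-\partial y=1+\frac TE+\frac T{3D},\qquad G_2=y^2-\partial y^2=1+\frac{8T}{3E}.$$

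\begin{lemma}\label{limit}
There are outer polynomials $P_1,\dots,P_5$ with monomials of nonnegative weight, and constants $c_k,\delta>0$, such that $\bar P_k=c_k-u_k$,
\begin{equation}\label{lim}
\sum_k\bar N_k\frac{P_k^a}{u_k}=\frac94(G_1-1),\qquad\sum_k\bar N_k\frac{P_k^n}{u_k}=\frac34(G_2-1),
\end{equation}
and $P_k-\delta(T+z)^4-\delta\mathcal B_0$ has nonnegative coefficients.
\end{lemma}

\begin{proof}
Start with
$$P_1=P_2=4z/T,\qquad P_3=3T,\qquad P_4=T,\qquad P_5=\tfrac12(T+T^2+Tz)+4TD .$$
The constants $c_k$ are $1,3,4,4,16$. We have $P_5^a=15T/2$ and $P_5^n=4TD$, so \eqref{lim} follows from $3D-E=8$.

Let $\Psi'=(z+T+2D)/7$, which has value $1$. Suppose that $T$ and the monomials of $T\Psi'$ occur in a polynomial, as they do in $P_5$. Add successively small multiples of $T^i(\Psi'-1)^2$ for $i=1,2,3$, and then of $T^4(\Psi_0-1)^2$. The coefficients stay positive, the weights stay nonnegative, and all the monomials of $\mathcal B_0$ now occur. Lemma~\ref{pos} then introduces any finite set of outer monomials of weight at least $4$. These changes lie in $I^2$, so they preserve $\bar P$, $P^a$ and $P^n$.

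To apply this for $k\leq4$, first add to $P_1$ and $P_2$ a small multiple of
$$TD^2+2T+z^3D/T+z^3/T-5z/T,$$
whose value is the constant $11$. Then add a smaller multiple of $T(\Psi'-1)$ to $P_1,\dots,P_4$. This changes the two sums in \eqref{lim} by arbitrarily small elements of fixed finite--dimensional subspaces of $(ED)^{-1}\RR[z,T^{-1}]$ and $E^{-1}\RR[z,T^{-1}]$.

The elements $T-z-1$ and $D+z-3$ of $I$ have $(P^a,P^n)=(1,0)$ and $(z-D/2,D)$. So the change is cancelled by adding to $P_5$ a combination of these two with small outer coefficients. Multiplying this combination by a power of $T-z$, we may assume that its monomials have weight at least $4$. We can arrange beforehand that they occur in $P_5$, and then positivity is preserved.
\end{proof}

It remains to pass from approximate solutions to exact ones. The difference $H$ of two solutions of \eqref{en} satisfies
\begin{equation}\label{hom}
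H+N^{-1}(\mathfrak d_1+2\mathfrak d_2)H=0\quad\text{on }z=z',\qquad\mathfrak d=\frac s{1+s}\frac d{ds}=\frac{zDE^3}{3T^5}\frac d{dz},
\end{equation}
where the subscript indicates the variable. In particular this holds for $H_F$ when all the $F_k$ lie in $I$. The next lemma is a converse, with a loss of powers of $\ep$.

\begin{lemma}\label{exact}
There is an integer $j_0$ with the following property. Let $H\in(\cK\oplus\RR\frac1{zy})\otimes\cR$ be bounded, divisible by $(zDE)^{j_0}$ in the second variable, and satisfy \eqref{hom}. Then $H=H_F$ for some $F=(0,0,0,0,F_5)$ with $F_5\in I$ and $F_5=O(\ep^{-j_0})$.
\end{lemma}

\begin{proof}
Let $z_0=0,z_1,\dots,z_{15}$ be the zeros of $z,D,L_0,\dots,L_{13}$. Put $\Omega=\prod(z-z_i)$ and $\mathcal W=\{\pi(z)/\Omega^2:\deg\pi\leq30\}$. With $\lambda_\mu=\mu_z/\mu$ we have
$$Q_\mu/\Theta=\tfrac12(\lambda_\mu)_z+\tfrac14\lambda_\mu^2+\tfrac12\mathfrak h\lambda_\mu,\qquad\mathfrak h=\big(\log(W\sqrt\Theta/u_5)\big)_z .$$
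The first two terms belong to $\mathcal W$. The function $\mathfrak h$ has a triple pole at $1/3$, and $\mathfrak h(\infty)=N/18$.

Write $\hat H=u_5(z')H/(N_5\Theta(z))$. As a function of $z$, it has at most double poles at the $z_i$, at most a triple pole at $1/3$, and it is $O(1/z)$. So it lies in $\mathcal W\otimes\cR$ exactly when its principal part at $1/3$ and its coefficient of $1/z$ at infinity vanish.

For $F_5=\sum c_\mu\mu\in I$, put $\ell(z,z')=\sum c_\mu\mu(z')\lambda_\mu(z)$. Differentiating $\bar F_5=0$ twice gives the second of the identities
$$\hat H_F\equiv\tfrac12\mathfrak h\,\ell\mod\mathcal W\otimes\cR,\qquad\hat H_F(z,z)=\tfrac14\partial_1\ell(z,z).$$
Let $\varrho_1,\dots,\varrho_{15}\in I$ be the relations $D+z-3$ and $L_j-z-\epsilon_j$. The function $\ell_i$ attached to $\varrho_i$ is a nonzero constant multiple of $(z-z')/(z(z-z_i))$. Multiplying $F_5$ by a polynomial $G$ multiplies $\ell$ by $\bar G(z')$. Hence every $\ell=(z-z')\pi(z)/\Omega(z)$ occurs, where $\pi$ has degree at most $14$ and coefficients in $\cR$.

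By Hermite interpolation we prescribe the coefficient of $z^{14}$ in $\pi$, its $2$--jet at $1/3$, and its value at $z'$. We do so in such a way that $\hat H-\hat H_F$ lies in $\mathcal W\otimes\cR$ and vanishes on the diagonal. This only requires division by a fixed power of $zDE$ in the second variable.

By \eqref{hom}, the remainder vanishes to second order on the diagonal. So it equals $(z-z')^2\pi(z)/\Omega^2$ with $\deg\pi\leq28$, and it is an $\cR$--linear combination of the $\ell_i\ell_j$. Since $F_5=G\varrho_i\varrho_j$ has $\hat H_F=\frac12\bar G(z')\ell_i\ell_j$, the remainder is attained too. All these operations use finitely many constants which are rational in $\ep$, and the estimate follows.
\end{proof}

\begin{prop}\label{correct}
Let $H=K+g(z')/(3zy)$ satisfy \eqref{en}. Assume that $EDg$ is bounded in $\cR$, and that $(ED)(z')K$ lies in $\cK\otimes\cR$ with $\beta$--coordinate divisible by $D$. Let $F$ be bounded, with
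$$\bar F_k=c_k-u_k+O(\ep^{1/8}),\qquad(ED)(z')(K-K_F)=O_*(\ep^{1/8}).$$
Then there is $F'$ such that $\bar F_k+\bar F'_k=c_k-u_k$ and $H_{F+F'}=H$. Each $F'_k$ has the form
\begin{equation}\label{form}
\ep^{1/8}\Big(\sum_{p\in\mathcal C}Y^pF_{k,p}+\sum_{i=1}^3\omega_i(Z_i-Z_i^{-1})F_{k,i}+\ep\tilde F_k\Big),
\end{equation}
where the $F_{k,p}$ and $F_{k,i}$ are bounded and outer, and $\tilde F_k$ is bounded.
\end{prop}

\begin{proof}
We call {\em data} the five values $\bar F_k$ together with $(ED)(z')K_F$. All the quotients $ED/u_k$ are polynomials in $z$. So the data lie in $\cR^5\oplus(\cK\otimes\cR)$, and their $\beta$--coordinate is divisible by $D$.

{\bf Step 1.} Any data of size $O_*(1)$ can be attained up to $O_*(\ep^{1/4})$, by a linear procedure. By \eqref{outer} we may suppose that their coefficients are outer. We first match the five values by outer polynomials. We then match $\alpha$ and $\beta$ by adding multiples of $T-z-1$ and $D+z-3$ to $F_5$, as in Lemma~\ref{limit}. We match the component in $\cV_4$ by terms $\mu(Y^p-1)$, using (Y2). Finally we match the coefficients of $t^{-i}$, $i\leq3$, by bounded multiples of $\omega_i\mu(Z_i-Z_i^{-1})$, using (Z). By Lemma~\ref{labels}, the errors in the stronger norm are of order $\ep/\omega_1$ or $\omega_i/\omega_{i+1}$, where $\omega_4=1$. Both ratios equal $\ep^{1/4}$.

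{\bf Step 2.} Fix a large integer $b$. Repeating Step 1 finitely many times makes the error in the data $O_*(\ep^b)$. Let $J=(zDE)^{j_0+10}$. The data modulo $J$, and modulo $DJ$ in the $\beta$--coordinate, form a space of fixed finite dimension, with representatives polynomial in $z$. On this space, Step 1 followed by taking the data is $\Id+O(\ep^{1/4})$, and so it is invertible. We can therefore also make the error divisible by $J$.

Now add to each $F_k$ a polynomial multiple of $J$ equal to the remaining error in its value. The five values become exact. Denote the remaining error in $H$ by $K^\circ+g^\circ/(3zy)$. Then $EDK^\circ$ is $O(\ep^b)$ and divisible by $(zDE)^{j_0+8}$, while $EDg^\circ$ is bounded.

{\bf Step 3.} By Lemma~\ref{energy}, this error satisfies \eqref{hom}. That is,
$$(1+N^{-1}\mathfrak D)g^\circ=-3zy\,\big(1+N^{-1}(\mathfrak d_1+2\mathfrak d_2)\big)K^\circ\big|_{z'=z},\qquad\mathfrak D=2\mathfrak d-\mathfrak d\log(zy).$$
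The operator $\mathfrak D$ preserves the bounded elements of $(ED)^{-1}\cR$. Substituting this equation into itself finitely many times gives $EDg^\circ=O(\ep^b)$.

Suppose that $g^\circ$ has order $j\geq-1$ at $z=0$, $3$ or $1/3$. Then $1+N^{-1}\mathfrak D$ multiplies its leading coefficient by $1+\frac{2j-1}N$, $1+\frac{2j-1}{2N}$ or $1$, respectively. None of these is zero. Hence $g^\circ$ vanishes at these points to the same order as the right hand side, and it is divisible by $(zDE)^{j_0}$. For $b=j_0+2$, Lemma~\ref{exact} removes the error by a correction of size $O(\ep^2)$.
\end{proof}

\section{The base metric}\label{s4}

We choose constants in the order $A_0,\Lambda_0,\Lambda_1,\Lambda_2,\Lambda_3$, and take $N$ large at the end. The constants $\Lambda_1,\Lambda_2,\Lambda_3$ affect coefficients of rational functions, but not the bounds on their degrees. So the finite sets of monomials used below can be fixed before these three constants are chosen.

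In $P_k$ we list the terms of $\delta(T+z)^4$ separately, and we give them the labels $\vartheta_\mu=(-1)^{l_\mu}c_k/\delta$. All other terms have $\vartheta_\mu=0$. Since $T-z$ has value $1$,
\begin{equation}\label{theta}
\sum_\mu c_\mu(1-\vartheta_\mu)\mu=-u_k .
\end{equation}
Put
$$b_\mu=a_\mu/3+A_0^2(1-\vartheta_\mu),\qquad\gamma=1+16A_0^2/3 .$$
The terms with $\vartheta_\mu\neq0$ have weight $4$. So we can fix $A_0>0$ so small that every term satisfies
\begin{equation}\label{A0}
b_\mu>100A_0^2\,|\vartheta_\mu(1-\vartheta_\mu)| .
\end{equation}
By \eqref{lim} and \eqref{theta},
\begin{equation}\label{bsum}
\sum_k\bar N_k\sum_\mu c_\mu b_\mu\,\mu/u_k=\tfrac34(G_1-\gamma).
\end{equation}

\begin{lemma}\label{prob}
Let $\mathfrak t=\Lambda_0\Theta_0\sum_i\eta_i^2\in\cV_{14}$. If $\Lambda_0$ is large, then for each term $\mu$ of $P_k$ there is a finitely supported probability $\pi_\mu$ on $\mathbb Z^{10}$, positive on $\mathcal C$, such that
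$$\sum_p\pi_\mu(p)\,\kappa_{\mu Y^p}=\tfrac43b_\mu\mathfrak t+(\vartheta_\mu-1)\upsilon_k .$$
\end{lemma}

\begin{proof}
By \eqref{quad} and (Y1), it suffices that $\pi_\mu$ have a certain mean $\bar p$ and second moments $\frac43b_\mu\Lambda_0\Id+C$. Here $\bar p$ and $C$ do not depend on $\Lambda_0$. Spread mass $1/2$ uniformly on $\mathcal C$, and let $j=\lfloor\Lambda_0^{3/4}\rfloor$. Symmetric masses of size $O(j^{-2})$ at the points $\pm j(e_i\pm e_{i'})$ give the off--diagonal moments. Masses of order $\Lambda_0/j^2$ at $\pm je_i$, which differ by $\bar p_i/j$, give the diagonal moments and the mean. They are positive and tend to zero as $\Lambda_0\to\infty$. Put the remaining mass at the origin.
\end{proof}

Define
$$\chi_j=\frac{t^j}{t^2\Pi}\quad(0\leq j\leq12),\qquad\chi=\frac{(1+t^2)^6}{t^2\Pi},\qquad\text{so that}\quad\sum_j\tbinom{12}j\chi_j^2=\chi^2 .$$
The products $\chi_i\chi_j$ span $\cV_8$, and together with the $\chi_j$ they span $\cV_4$. Write $\mathfrak t=\sum\mathfrak t_{ij}\chi_i\chi_j$ with $\mathfrak t_{ij}$ symmetric. For $\Lambda_2$ large, the span of the $\chi_j$ has a basis $x_1,\dots,x_{13}$ with
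\begin{equation}\label{gram}
\sum x_i\otimes x_i=\Lambda_3\,\chi\otimes\chi+\Lambda_2\sum\tbinom{12}j\chi_j\otimes\chi_j+\sum\mathfrak t_{ij}\,\chi_i\otimes\chi_j .
\end{equation}
Each $\chi_j$ is a combination of the $x_i$ with coefficients $O(\Lambda_2^{-1/2})$, uniformly in $\Lambda_3\geq0$. With $\Lambda=\Lambda_2+\Lambda_3$ we have $\sum x_i^2=\Lambda\chi^2+\mathfrak t$.

Choose an odd integer $d_2=N/8+O(1)$ and put $d=N-d_2$, which is even. Choose the $m_k$ so that
\begin{equation}\label{count}
d=2(m_1+m_3+m_5).
\end{equation}
This is consistent with $\bar N_1+\bar N_3+\bar N_5=7/4$. Put $\nu_i=\ep^{-1/8}\omega_i$ for $i=1,2,3$. We split
$$\RR^d=\mathsf A\oplus\mathsf B\oplus\RR e_*\oplus\mathsf C_1\oplus\mathsf C_2\oplus\mathsf C_3\oplus\mathsf C_4\oplus\mathsf D$$
and define $X$ on the summands as follows.
\begin{itemize}
\item $\mathsf D$ has dimension $d_2$, and $X=y^2\Id$ on it.
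\item For $i\leq3$, $\mathsf C_i$ consists of $\lfloor\nu_iN\rfloor$ copies of $\RR^2$. On each copy,
$$yX^{-1}(v,v)=(v_0+\Lambda_1^{i^2}t^{-i}v_1)^2+v_1^2 .$$
\item $\mathsf C_4$ consists of $\lfloor N/100\rfloor$ copies of $\RR^{14}$. On each copy,
$$yX^{-1}(v,v)=\Big(v_0+10\sum x_iv_i\Big)^2+\sum_{i\geq1}v_i^2 .$$
\item $\mathsf A$ consists of $\lfloor N/6\rfloor$ copies of $\RR^3$, and $\mathsf B$ is the remaining summand, of dimension greater than $N/10$. On $\mathsf A\oplus\mathsf B\oplus\RR e_*$ we put $X=y\,\Id$.
\end{itemize}
Finally, let
$$\psi=\sqrt{48\Lambda}\;N\,z\,\chi(t)/E .$$
On $[0,1/3)$ we have $t\geq1/\ep$, so these functions have no poles there. Since $\det X=y^N$ and $w^2=3r^2/y$, the metric \eqref{base} satisfies the assumptions of Section~\ref{s2}. We note that
\begin{equation}\label{psi}
\frac{y\psi^2}{Nw^2}=\Lambda(\ep t-1)(1+3\ep t)\chi^2,\qquad\frac{y\psi}{w^2}=\sqrt{\Lambda/3}\,(1+3\ep t)\chi .
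\end{equation}

Call a symmetric matrix {\em admissible} if it preserves all the summands and copies above, is scalar on $\mathsf B$ and on $\mathsf D$, and is the same on all the copies within each $\mathsf C_i$. Matrices are estimated in the operator norm. For admissible $C$ put
$$\sk(C)=N^{-1}\tr(C\Gamma)\in\cK ,$$
and let $I_1$ be the orthogonal projection onto $\mathsf D^\perp$. In $\sk(I_1)$, the contribution of $\psi$ cancels the large term $\Lambda\chi^2$ coming from $\mathsf C_4$. Since $\nu_1/\omega_2=\nu_3=\ep^{1/8}$, we get
\begin{equation}\label{kI}
\sk(I_1)=(\tfrac34+\mathfrak t)/y+O_*(\ep^{1/8}).
\end{equation}
The map $\sk$ has a linear right inverse $\sigma$ with admissible values and the following properties.
\begin{itemize}
\item $\sigma(1/y)=(N/\dim\mathsf B)\,\Id_{\mathsf B}$ and $\sigma(1/y^2)=(N/d_2)\,\Id_{\mathsf D}$.
\item For $i\leq3$, $\sigma(t^{-i}/y)$ is off--diagonal on $\mathsf C_i$, of norm at most $(\nu_i\Lambda_1^{i^2})^{-1}$, and vanishes elsewhere.
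\item For $\kappa\in\cV_4$, $\sigma(\kappa/y)$ is supported on $\mathsf C_4\oplus\mathsf B$. Its norm is at most $C\Lambda_2^{-1/2}\|\kappa\|$, with $C$ an absolute constant.
\end{itemize}
For the last property, express $\kappa$ through the $x_i$ and the $x_ix_j$, and cancel the resulting constant on $\mathsf B$. Both $\sigma$, with respect to the stronger norm, and $\sigma\circ\sk$ are bounded as $N\to\infty$.

\begin{lemma}\label{Sest}
The matrix $S_X$ is admissible, and its restriction to $\mathsf D$ has no pole at $z=3$. In $\cR$ we have
\begin{gather*}
ED\,(S_X-G_1I_1-G_2\Id_{\mathsf D})=O(\ep),\qquad ED\,S_H=O(N),\\
ED\,S_*=z\cdot O(\ep\sqrt N),\qquad ED\,(S_V-S_H)=z^2\cdot O(\ep^2N).
\end{gather*}
\end{lemma}

\begin{proof}
In $\cR$, the function $1/(t-j)$ is $O(\ep)$. So $X=y(\Id+O(\ep))$ on $\mathsf D^\perp$, and $\psi=z\cdot O(N\ep^4)$. Insert this in \eqref{S}, and use $N\ep^4=\ep\sqrt N$. At $z=3$, the function $\Theta$ is regular and the first order coefficient of $\Delta_f$ has a simple pole. At $z=1/3$ they vanish to orders four and one. This gives the stated bounds on the poles at these points. Finally, if $\psi=c\,r^2+O(r^4)$, then $\mathcal J=O(r^2)$ and $\frac12\psi'^2-2\psi^2/w^2=O(r^4)$. This gives the factors $z$ and $z^2$.
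\end{proof}

There are $N+O(1)$ blocks. We assign each of them to a copy of $\RR^3$ in $\mathsf A$, with at most seven blocks to a copy. In its copy, every block has the same vector
$$A=(A_0,A_1(t),A_2(t)).$$

\begin{lemma}\label{trace}
Let $\Lambda_2$ be large, and let $\Lambda_3$ be large in terms of $\Lambda_2$. Then for large $N$ there are bounded $A_1,A_2\in\cV_4$ and a positive admissible matrix
$$G_0=\gamma I_1+\Id_{\mathsf D}-\sigma(\upsilon/y)+O(\ep^{1/8})$$
for which {\rm(e)} holds. Moreover, $\sk(G_0)=\gamma\,\sk(I_1)+\frac1{8y^2}-\frac\upsilon y+O_*(\ep^{1/8})$.
\end{lemma}

\begin{proof}
Let $\Xi=N^{-1}\tr S-\bar U$. Condition (e) reads $\sk(G_0)=\Xi+(\sum N_k)|A|^2/y$.

As $r\to\infty$, $\tr S$ tends to $d$, while $U$ tends to $1/2$ for $k=1,3,5$ and to $0$ for $k=2,4$. So $\Xi$ vanishes at $z=1/3$ by \eqref{count}. It is regular at $0$ and $\infty$. Its poles have order at most $2$ at $z=3$, at most $12$ at $t=0$, and at most $4$ at $t=1,\dots,13$. We compute it on the two circles used in Lemma~\ref{labels}. On $|z-3|=1$ its limit is
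$$\frac78+\frac1{3zy}-\frac1s+\partial\log\big(E^{7/4}D^{11/4}T^{-2}\big)=\frac3{4y}+\frac1{8y^2}.$$
On $|t|=14$ we use \eqref{S}, \eqref{psi} and $w^2/N=-3+O(\ep)$. The result is
$$y\,\Xi=\frac34+\frac1{8y}-\mathfrak e-\upsilon-\frac{\Theta_0}2\sum_{i=1}^3\nu_i\,i^2\Lambda_1^{2i^2}t^{-2i-2}+O(\ep),$$
where
$$\mathfrak e=\frac{\Theta_0}2\Big(\sum\dot x_i^2-\Lambda\dot\chi^2\Big)+\frac\Lambda3\chi^2 .$$

We claim that $(t^4\Pi^2)^2(\mathfrak e+\gamma\mathfrak t)$ is a positive polynomial of degree $56$. By \eqref{gram}, the tensor $\sum x_i\otimes x_i-\Lambda\chi\otimes\chi$ does not depend on $\Lambda_3$, and its image under multiplication is $\mathfrak t$. The function $\mathfrak t$ has poles of exact order $6$ at $0$ and $2$ at $1,\dots,13$, with negative leading coefficients. The leading coefficients of $\sum\dot x_i^2-\Lambda\dot\chi^2$ are positive multiples of these. Since $\Theta_0<0$, the function $\mathfrak e+\gamma\mathfrak t-\Lambda\chi^2/3$ tends to $+\infty$ at these points, with orders $12$ and $4$. It is independent of $\Lambda_3$, and it is $O(t^{-14})$. On the other hand, $\chi^2$ is positive and asymptotic to $t^{-8}$. The claim follows for $\Lambda_3$ large.

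The space $\cV$ contains functions of each order $t^{-1},\dots,t^{-7}$. Hence, up to an element $\gamma\mathfrak t-\upsilon+O(\ep)$ of $\cV$, the principal part of $y\,\Xi$ at $t=0,\dots,13$ equals $-\pi(t)/(t^4\Pi^2)^2$. Here $\pi$ has degree $56$ and differs from the polynomial of the claim by $O(\ep^{1/8})$. For large $N$ it is positive, so it is a sum of two squares of bounded polynomials of degree at most $28$. This gives $A_1,A_2\in\cV_4$ with $(\sum N_k)(A_1^2+A_2^2)=\pi/(t^4\Pi^2)^2$.

Now $\Xi':=\Xi+(\sum N_k)|A|^2/y$ belongs to $\cK$, and
$$\Xi'=\frac{\frac34+4A_0^2+\gamma\mathfrak t-\upsilon}y+\frac1{8y^2}+O(\ep).$$
Since $\frac34+4A_0^2=\frac34\gamma$, the matrix $G_0=\gamma I_1+\sigma(\Xi'-\gamma\,\sk(I_1))$ has the required properties by \eqref{kI}.
\end{proof}

\section{Proof of the main theorem}\label{s5}

Condition (e) of Proposition~\ref{system} is now satisfied. We construct the terms and their frequencies so that (a)--(d) hold.

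\medskip
{\bf Step 1. The terms.} Write the function \eqref{Hstar} as $H^*=K^*+g^*(z')/(3zy)$. Then $g^*=(S_V+(m-2)S_H)/N^2$ and
\begin{equation}\label{Kstar}
K^*(z,z')=\sk\big(S_X(z')-G_0\big)(z)-\frac{2S_*(z')\psi(z)}{Nw^2(z)}+\Big(\sum N_k\Big)\frac{2A(z)\cdot A(z')-|A(z')|^2}{y(z)} .
\end{equation}
By Lemmas~\ref{energy}, \ref{Sest} and \ref{trace}, $H^*$ satisfies the assumptions on $H$ in Proposition~\ref{correct}. Up to an error which is $O_*(\ep^{1/8})$ after multiplication by $(ED)(z')$, the coordinates of $K^*$ are
$$\alpha=\tfrac34(G_1(z')-1),\qquad\beta=\tfrac18(G_2(z')-1),\qquad\kappa=(G_1(z')-\gamma)\,\mathfrak t+\upsilon .$$
With $P_k=\sum c_\mu\mu$, define
$$F^0_k=\sum_\mu c_\mu\,\mu\sum_p\pi_\mu(p)Y^p+\sum_{i=1}^3\omega_i(Z_i+Z_i^{-1})\mathcal B_0+\ep\mathcal B .$$
The term $\mu Y^p$ inherits the label $\vartheta_\mu$, and the other terms have label zero. We have $\bar F_k^0=c_k-u_k+O(\ep^{1/4})$. The function $K_{F^0}$ has the same coordinates as $K^*$, up to an error of the same size. For $\alpha$ and $\beta$ this follows from Lemma~\ref{labels} and \eqref{lim}. For $\kappa$ it follows from Lemma~\ref{prob}, \eqref{theta}, \eqref{bsum} and (Z). Proposition~\ref{correct} therefore gives a correction $F'$ of the form \eqref{form}.

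We say that the three groups of terms, in $F_k^0$ and in \eqref{form}, have {\em level} $4$, $i$ and $0$, respectively. At level $i$ the coefficients of $F^0$ have size $\omega_i$, where $\omega_4=1$ and $\omega_0=\ep$. Those of $F'$ are smaller by a factor $\ep^{1/8}$.

Among its terms with label zero, $F^0_k$ contains positive multiples of $Y^p\mathcal B_0$ for $p\in\mathcal C$, of $\omega_iZ_i^{\pm1}\mathcal B_0$, and of $\ep\mathcal B$. We apply Lemma~\ref{pos} to each of these. For large $N$ we obtain polynomials $F_k$ with positive coefficients, which differ from $F_k^0+F_k'$ by an element of $I^3$ at each level. The terms with nonzero label are unchanged. All new terms, and all terms of level at most $3$, have weight at least $1$. We have
\begin{equation}\label{solved}
\bar F_k=c_k-u_k,\qquad K_F=K^*,\qquad g_F=g^* .
\end{equation}
The last identity is condition (d).

By Lemma~\ref{pos} we may also include finitely many prescribed monomials of weight at least $4$: outer ones at level $4$ with coefficients bounded below, and arbitrary ones at level $0$ with coefficients at least a constant times $\ep$. Together with \eqref{outer} and multiplication by a power of $T-z$, this gives the following rule.
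\begin{itemize}
\item[($*$)] Let $\phi=z^j\cdot O(\ep^c)$ in $\cR$, with a set of monomials known in advance. Then $\phi=\sum c_\mu d_\mu\mu$, where the sum runs over terms of $F_k$ with $l_\mu\geq j$, and $d_\mu=O(\ep^c)$.
\end{itemize}
The same holds for functions with values in the admissible matrices. We shall apply ($*$) to errors made of the functions of Section~\ref{s4} and of sums $\sum c_\mu\phi_\mu\mu$. In these sums, $\phi_\mu$ is affine in the exponents on the terms of each level with label zero. Such sums are unaffected by the added elements of $I^3$. So the required monomials are known in advance, and there is no circularity.

\medskip
{\bf Step 2. The moments of the frequencies.} Let $e_0$ be the first basis vector of the copy of $\RR^3$ assigned to a block. By \eqref{theta}, \eqref{solved} and ($*$), there are vectors
$$\bar v_\mu=(1-\vartheta_\mu)A_0e_0+O(\ep)$$
in this copy with $\sum c_\mu\mu\,\bar v_\mu=-u_kA$. They will be the means $\EE_\mu v$.

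By Lemma~\ref{Sest} and ($*$), applied in $F_5$, there are numbers $s_\mu=O(\ep)$ and $d_\mu=O(\ep^2)$ such that
$$\langle s_\mu\rangle=S_*/\sqrt N,\qquad\langle d_\mu\rangle=(m-2)(S_V-S_H)/N^2 .$$
Here $s_\mu=0$ if $l_\mu=0$, and $d_\mu=0$ if $l_\mu\leq1$. We shall require
\begin{equation}\label{qmom}
\EE_\mu q=0,\qquad\EE_\mu qv=s_\mu e_*/\sqrt N,\qquad\EE_\mu q^2=\zeta_\mu/N+d_\mu .
\end{equation}
In view of (d), this gives (a) and the last two identities in (c).

For the first identity in (c), let $M_k$ be $N/m_k$ times the sum of $e_0e_0^T$ over the blocks of type $k$. For large $N$ we have $\|M_k\|<100$. For a term of level $i$, put
$$J_\mu=10^{-3}\sum_{\max(i,1)\leq j\leq3}\nu_j^{-1}\,\Id_{\mathsf C_j}.$$
We claim that there are admissible matrices
\begin{equation}\label{B}
B_\mu=\tfrac43b_\mu I_1+\sigma(\beta_\mu/y^2)+(1-\vartheta_\mu)\big(A_0^2M_k-\sigma(\upsilon_k/y)\big)+J_\mu+O(\ep^{1/8}),
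\end{equation}
with the error supported on $\mathsf D^\perp$, such that
\begin{equation}\label{Bsum}
\langle B_\mu\rangle=S_X-G_0-4\sum_{\rm blocks}AA^T .
\end{equation}
On $\mathsf D$, this is the $\beta$--coordinate of $K_F=K^*$. On $\mathsf D^\perp$, the explicit part of \eqref{B} satisfies \eqref{Bsum} up to $(ED)^{-1}O(\ep^{1/8})$. This follows from \eqref{theta}, \eqref{bsum}, Lemmas~\ref{Sest} and \ref{trace}, and the bound $\omega_i/\nu_j\leq\ep^{1/8}$ for $j\geq i$. The error is removed by ($*$), which proves the claim.

With these moments, the right hand side of (b) would have mean
$$\tilde K_\mu=\sk(B_\mu)-\frac{2\bar v_\mu\cdot A}y-\frac{2s_\mu\psi}{\sqrt N\,w^2}\in\cK .$$
Comparing \eqref{Bsum} with \eqref{Kstar}, we find $\langle\tilde K_\mu\rangle=K^*=\langle K_\mu\rangle$ as $\cK$--valued functions. Therefore \eqref{Bsum} remains true for the matrices $B_\mu+\sigma(K_\mu-\tilde K_\mu)$, and for these (b) holds in the mean. We define
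$$C_\mu=B_\mu+\sigma(K_\mu-\tilde K_\mu)-\frac N{m_k}\sum_{\text{blocks of type }k}\bar v_\mu\bar v_\mu^T .$$
If $v$ has mean $\bar v_\mu$ and covariance $C_\mu/N$, the first identity in (c) follows.

\medskip
{\bf Step 3. Positivity of the covariances.} On $\mathsf D$, the matrix $C_\mu$ is a positive multiple of $\beta_\mu$, which is nonnegative for large $N$ by Lemma~\ref{labels}. We show that $C_\mu$ is uniformly positive on $\mathsf D^\perp$. We have $\sk(M_k)=1/y$ and $b_\mu-A_0^2(1-\vartheta_\mu)=a_\mu/3$. So Lemma~\ref{labels} and \eqref{kI} give
$$\sigma(K_\mu-\tilde K_\mu)=\sigma\Big(\frac{\kappa_\mu-\frac43b_\mu\mathfrak t+(1-\vartheta_\mu)\upsilon_k}y\Big)-\sigma\sk(J_\mu)+o(1).$$
Hence, on $\mathsf D^\perp$,
$$C_\mu=\tfrac43b_\mu I_1+A_0^2\vartheta_\mu(1-\vartheta_\mu)M_k+J_\mu-\sigma\sk(J_\mu)+\sigma\Big(\frac{\kappa_\mu-\frac43b_\mu\mathfrak t}y\Big)+o(1).$$
The first two terms add up to at least $\frac13b_\mu I_1$, by \eqref{A0}.

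At level $4$ we have $J_\mu=0$ and $\kappa_\mu\in\cV_4$. The remaining term is then $O(\Lambda_2^{-1/2})$, and $C_\mu$ is positive for $\Lambda_2$ large.

At level $i\leq3$ we have $\vartheta_\mu=0$, $b_\mu\geq1/3$ and $\kappa_\mu\in\cV_{\max(i,1)}$. Moreover, up to a negligible rounding error,
$$y\,\sk(J_\mu)=10^{-3}\sum_{\max(i,1)\leq j\leq3}\big(2+\Lambda_1^{2j^2}t^{-2j}\big).$$
On each $\mathsf C_j$ in this range, $J_\mu$ equals $10^{-3}\nu_j^{-1}\Id$. The off--diagonal entries there are at most $C(\nu_j\Lambda_1)^{-1}$, where $C$ depends only on the list of monomials. For $j=2$ this uses $\Lambda_1^2/\Lambda_1^4\leq1/\Lambda_1$. We fix $\Lambda_1>10^3C$. On $\mathsf B$, the constant term subtracts at most $6/100$ from $\frac43b_\mu\geq4/9$. All that remains comes from $\cV_4$, and it is small once $\Lambda_2$ is large in terms of $\Lambda_1$. We then fix $\Lambda_3$ by Lemma~\ref{trace}.

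\medskip
{\bf Step 4. The frequencies.} We must realize these moments so that (b) holds for each frequency, and not only in the mean. Fix a block and a term, and write $v=\bar v_\mu+\tilde v$.

Choose a symmetric distribution of $q$ with the second moment in \eqref{qmom}. For $l_\mu\leq1$ this is automatic, since $\zeta_\mu/N=l_\mu$. For $l_\mu\geq2$, the required moment tends to $l_\mu$, which lies strictly between the extreme values of $q^2$.

Let $\tilde v_*=\pm(C_\mu(e_*,e_*)/N)^{1/2}$. We correlate its sign with that of $q$, so that the pair $(q,\tilde v_*)$ is symmetric and $\EE_\mu q\tilde v_*=s_\mu/\sqrt N$. This is possible because $s_\mu\to0$.

On $\mathsf A\oplus\mathsf D$, take an orthonormal eigenbasis $\{\mathbf e_i\}$ of $C_\mu$ adapted to the summands and copies, with eigenvalues $\gamma_i$. Put $\tilde v=\sum\pm(\gamma_i/N)^{1/2}\mathbf e_i$ there, with independent signs.

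The contribution of the components chosen so far to the right hand side of (b) differs from its mean by
$$\delta K=\frac{2\,\tilde v\cdot(\bar v_\mu-A)}y-2\big(q\tilde v_*-\EE_\mu q\tilde v_*\big)\frac\psi{w^2}.$$
This is an element of $\cK$ of size $O(N^{-1/2})=O(\ep^3)$, with zero $\beta$--coordinate. So $\sigma(\delta K)$ tends to zero, has mean zero, and is supported on $\mathsf B$ and the $\mathsf C_i$. The matrix $C_\mu-\sigma(\delta K)$ is still positive there.

Each of these summands has the form $\RR^a\otimes\RR^b$ with $b\geq a$, and the matrix acts on it as $C\otimes\Id$. Conditionally on the previous choices, and independently on each summand, take
$$\tilde v=(b/N)^{1/2}\,C^{1/2}\mathcal O .$$
Here $\mathcal O$ is uniformly distributed among the $a\times b$ matrices whose rows are distinct coordinate vectors with arbitrary signs. This $\tilde v$ has mean zero and covariance $(C\otimes\Id)/N$. Since $\mathcal O\mathcal O^T=\Id$, every outcome satisfies $\Gamma(\tilde v,\tilde v)=\sk(C\otimes\Id)$.

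The deviation $\delta K$ is thus cancelled exactly, and (b) holds for every frequency. The covariance of $v$ is $C_\mu/N$, and \eqref{qmom} holds. So all the conditions of Proposition~\ref{system} are satisfied.

\medskip
{\bf Step 5. Conclusion.} Fix a large odd $N$. Propositions~\ref{system} and \ref{lott} give a complete soliton $Ric+\nabla^2f=-g$ on a Euclidean space of some dimension $n_0$. Its scalar curvature is the constant $m-n_0$. On $\mathsf B$, the Hessian of $f$ has the eigenvalue $-ry'/(2y)$. So the Ricci tensor has the eigenvalue
$$-1+\frac{s\,y_s}y=-1+\frac{8z}{3(1+z)^2},\qquad0\leq z<\frac13 .$$
This takes every value in $[-1,-1/2)$, whereas a rigid soliton has only the eigenvalues $0$ and $-1$. Products with the Gaussian expanding soliton give all dimensions $n\geq n_0$, and Theorem~\ref{main} is proved. Corollary~\ref{cor} follows by taking $\lambda=-1-\rho R$ in \eqref{rho}. \qed

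\section{Concluding remarks and open questions}\label{s6}

\begin{enumerate}
\item Cao's conjecture for shrinking solitons remains open. We use the sign of $\lambda$ already in Proposition~\ref{lott}, where the extension in $x_0$ supplies negative Ricci curvature to the fibers. A shrinking example would need compact fibers, and we do not know a family of compact fibers with comparable freedom.

\item What is the smallest dimension of a complete nonrigid expanding soliton with constant scalar curvature? In our examples the critical set of $f$ also has very large codimension. Can this codimension be two?

\item The metrics of Theorem~\ref{main} have $R<0$. They solve \eqref{rho} with $\lambda>0$ whenever $\rho>1/|R|$, and in particular they are shrinking Einstein solitons in the sense of \cite{CM}. Thus, for $\rho>0$, constant scalar curvature and $\lambda>0$ do not by themselves force a splitting. This does not conflict with the rigidity expected in \cite{CM} under nonnegative sectional curvature.
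\end{enumerate}

\end{document}
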